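\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}

\title{Two Mirrors: A Short Proof of the Five Point Phase Transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of Schwartz's phase transition theorem for the Riesz
energy of $5$ points on the sphere, and hence of the $5$-electron case of
Thomson's problem. The proof uses no computer search. Its main step shows that,
for every positive exponent, each minimizer has two perpendicular mirror planes.
\end{abstract}

\section{Introduction}

\subsection{History and Context}

For $s>0$, the \emph{Riesz energy} of distinct points $x_1,\dots,x_N$ on the unit
sphere $S^2\subset\R^3$ is
\[
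R_s=\sum_{i<j}\|x_i-x_j\|^{-s}.
\]
A \emph{minimizer} is a configuration of least energy. Minimizers exist by
compactness, and we count them up to isometry and relabeling. The case $s=1$ is
Thomson's problem [{\bf Th}].

For $N=2,3,4,6,12$ one configuration is optimal for all $s$; see [{\bf CK}]. For
$N=5$ two shapes compete. The \emph{triangular bi-pyramid} (TBP) consists of the
two poles and an equilateral triangle inscribed in the equator. A \emph{four
pyramid} (FP) consists of the north pole and a square inscribed in a circle of
latitude. The following earlier work is relevant.

\begin{itemize}
\item Melnyk, Knop and Smith [{\bf MKS}] found numerically that the minimizer
changes from the TBP to an FP near $s=15.048$.

\item Dragnev, Legg and Townsend [{\bf DLT}] proved that the TBP minimizes the
logarithmic energy, using mirror symmetries of stationary configurations.
Dragnev and Musin [{\bf DM}] classified the stationary logarithmic
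configurations of $d+2$ points on $S^{d-1}$ by a rank argument. They pose the
Riesz case of $5$ points on $S^2$ as an open problem.

\item Schwartz settled $s=1,2$ with computer assistance [{\bf S1}]. He then
proved that the phase transition occurs [{\bf S2}], [{\bf S3}], building on an
interpolation idea of Tumanov [{\bf T}]. The proof in [{\bf S3}] combines
interpolation, local estimates, symmetrization by computer algebra, and an
interval arithmetic search through more than $3\times10^8$ boxes. We know of no
other proof.

\item Semidefinite programming gives numerically sharp $5$-point bounds for
$s=1,\dots,7$ [{\bf dL}], and a computer-assisted solution of the $8$-point
problem [{\bf KLT}].
\end{itemize}

\subsection{The Main Results}

From now on $N=5$. Put $15_+=15+\frac{25}{512}$. The following is the main
theorem of [{\bf S3}], where the third statement is given for $s<15_+$.

\begin{theorem}[Phase Transition]
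There is a number $s_*\in(15,15_+)$ with these properties.
\begin{enumerate}
\item If $0<s<s_*$, the only minimizer of $R_s$ is the TBP.
\item If $s=s_*$, there are exactly two minimizers, the TBP and one FP.
\item If $s_*<s\le15.2$, there is exactly one minimizer, and it is an FP.
\end{enumerate}
\end{theorem}

For $\alpha,\beta\in(-1,1)$ let $X(\alpha,\beta)$ be the configuration
\[
(0,0,1),\qquad(\pm\sqrt{1-\alpha^2},\,0,\,-\alpha),\qquad
(0,\,\pm\sqrt{1-\beta^2},\,-\beta).
\]
Thus $X(0,\frac12)$ is the TBP and $X(t,t)$ is an FP. The new result that makes a
short proof possible is the following.

\begin{theorem}[Symmetry]
For every $s>0$, every minimizer of $R_s$ is isometric to some $X(\alpha,\beta)$.
\end{theorem}

The closest precedent for the Symmetry Theorem is [{\bf DM}]. We take from it the
plan of factoring the matrix of the force equations, and then using convexity to
limit the number of distinct values of an unknown. This matrix is a stress matrix
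in the sense of rigidity theory [{\bf Co}]. In the logarithmic case its row sums
are all equal, which leaves one unknown vector. For Riesz energies there are two
unknown vectors, and handling them is the work of \S\ref{sec:sym}. The family
$X(\alpha,\beta)$ appears in the last stage of [{\bf S3}], and so does the device
of counting the zeros of a sum of powers as a function of the exponent. We use no
results from these papers.

We do not treat $s>15.2$ beyond the Symmetry Theorem, nor the secondary results
of [{\bf S3}] on negative exponents and polynomial potentials.

\subsection{Verification}

After the notation of \S\ref{sec:prelim} and the assembly in \S\ref{sec:assembly},
the proof has three parts.

\medskip\noindent
{\bf Part A, Symmetry (\S\ref{sec:sym}):} The force equations produce one mirror
plane, and a concavity argument produces a second. This leaves a function of two
variables.

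\medskip\noindent
{\bf Part B, Two Candidates (\S\ref{sec:two}):} For $s\le15.2$, this function can
be minimized only at the TBP or at one particular FP.

\medskip\noindent
{\bf Part C, Crossing (\S\ref{sec:cross}):} The energies of the two candidates
cross exactly once.

\medskip
The numerical input consists of fewer than twenty values of elementary
expressions. They are displayed in Lemmas B3 and B4 and in \S\ref{sec:cross}, and
each can be checked on a pocket calculator. A decimal followed by dots is
truncated, not rounded.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Symmetric Family}

Throughout the paper
\[
m=s/2,\qquad n=m+1.
\]
The energy of $X(\alpha,\beta)$, multiplied by $2^m$, is
\[
f(\alpha,\beta)=\phi(\alpha)+\phi(\beta)+4(1-\alpha\beta)^{-m},\qquad
\phi(t)=2(1+t)^{-m}+(2-2t^2)^{-m}.
\]
Its value at the TBP is
\[
T=6+2^{-m}+\phi(\tfrac12),\qquad\text{where}\quad\phi(\tfrac12)=3(3/2)^{-m}.
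\]
For real $y$ define
\begin{align*}
F_1(y)&=2\beta\Big(\frac{1+\alpha}{1-\alpha\beta}\Big)^{y}+2\alpha(2-2\alpha)^{-y},\\
F_2(y)&=2\alpha\Big(\frac{1+\beta}{1-\alpha\beta}\Big)^{y}+2\beta(2-2\beta)^{-y}.
\end{align*}
The partial derivatives of $f$ are
\begin{equation}\label{grad}
f_\alpha=2m(1+\alpha)^{-n}(F_1(n)-1),\qquad
f_\beta=2m(1+\beta)^{-n}(F_2(n)-1).
\end{equation}
When $\alpha=\beta=t$ we have $F_1(n)=F_2(n)=2(1+2^{-n})\,t\,(1-t)^{-n}$. Hence
$f(t,t)$ has a unique minimum, at the root $t_m\in(0,1)$ of
\begin{equation}\label{tm}
(1-t)^n=2(1+2^{-n})\,t.
\end{equation}
The point $(t_m,t_m)$ is a critical point of $f$, and $t_m$ depends smoothly on
$m$. We set
\[
\Delta(m)=f(t_m,t_m)-T.
\]

\subsection{Exponential Sums}\label{sec:exp}

A function $y\mapsto\sum_{i=1}^kc_ir_i^{\,y}$, with distinct bases $r_i>0$ and
nonzero coefficients, has at most $k-1$ real zeros. To see this, divide by
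$r_1^{\,y}$, differentiate, and apply Rolle's Theorem and induction. We use this
fact twice, both times with $k=4$.

\section{Proof Assembly}\label{sec:assembly}

Besides the Symmetry Theorem we need two results.

\begin{theorem}[Two Candidates]
Let $0<m\le7.6$, and suppose that $(\alpha,\beta)$ minimizes $f$ on $(-1,1)^2$,
with $\alpha\le\beta$. Then either $(\alpha,\beta)=(0,\frac12)$, or else $m>3$ and
$\alpha=\beta=t_m\ge1/m$.
\end{theorem}

\begin{theorem}[Crossing]
If $3<m\le7.6$ and $t_m\ge1/m$, then $\Delta'(m)<0$. Moreover
$\Delta(7.5)>0>\Delta(15_+/2)$.
\end{theorem}

\begin{proof}[Proof of the Phase Transition Theorem]
Let $0<m\le7.6$. By the Symmetry and Two Candidates Theorems, every minimizer is
the TBP or $X(t_m,t_m)$. The sign of $\Delta(m)$ decides which of them occur.

If $\Delta(m)\le0$, then $X(t_m,t_m)$ is a minimizer. So $m>3$ and $t_m\ge1/m$,
and therefore $\Delta'(m)<0$. It follows that once $\Delta$ is nonpositive, it is
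negative at all later points of $(0,7.6]$. By the Crossing Theorem, $\Delta$ has a
zero $m_*\in(7.5,15_+/2)$. Thus $\Delta>0$ on $(0,m_*)$ and $\Delta<0$ on
$(m_*,7.6]$. Take $s_*=2m_*$.
\end{proof}

\section{The Symmetry Theorem}\label{sec:sym}

{\bf Reading Guide:} This is Part A. Here $m>0$ is arbitrary and $x_1,\dots,x_5$
is a minimizer.

\subsection{The Stress Matrix}

Let $D_{ij}=\|x_i-x_j\|^2=2-2x_i\cdot x_j$. Call $r\in\R^5$ a \emph{relation} if
$\sum_jr_jx_j=0$. Every relation satisfies
\begin{equation}\label{rel}
\sum_{j\ne i}r_jD_{ij}=2\sum_{j}r_j\qquad(i=1,\dots,5).
\end{equation}
Define the symmetric matrix $W=(w_{ij})$ by
\[
w_{ij}=D_{ij}^{-n}\quad(i\ne j),\qquad w_{ii}=-\sum_{j\ne i}w_{ij}\,x_i\cdot x_j.
\]
The Lagrange condition at $x_i$ says that $\sum_{j\ne i}w_{ij}x_j$ is a multiple
of $x_i$. In other words, each row of $W$ is a relation.

\begin{lemma}[A1]
We have $w_{ii}+w_{kk}\le2w_{ik}$ for all $i\ne k$, with strict inequality for
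some pair. In particular, $W$ is not positive semidefinite.
\end{lemma}

\begin{proof}
Let $r$ be row $i$ minus row $k$. Subtracting the instances $i$ and $k$ of
\eqref{rel} gives
\[
(2w_{ik}-w_{ii}-w_{kk})D_{ik}=\sum_{j\ne i,k}(w_{ij}-w_{kj})(D_{kj}-D_{ij}).
\]
Each term on the right is nonnegative, and vanishes only if $D_{ij}=D_{kj}$. If
equality held for all pairs, we would have five equidistant points in $\R^3$.
\end{proof}

\begin{lemma}[A2]
There are relations $z$ and $\mu\ne0$, with all $z_i>0$ and $\sum_i\mu_i=0$, such
that $W=zz^{\top}-\mu\mu^{\top}$.
\end{lemma}

\begin{proof}
Suppose that all the $x_i$ are orthogonal to a unit vector $\nu$. Given
$h\in\R^5$, move $x_i$ to $\sqrt{1-\epsilon^2h_i^2}\,x_i+\epsilon h_i\nu$. The
energy changes by $m\epsilon^2\,h^{\top}Wh+O(\epsilon^4)$, which can be made
negative by Lemma A1. So the $x_i$ span $\R^3$, and the relations form a
$2$-dimensional space.

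Let $\one=(1,\dots,1)^{\top}$. The relation $W\one$ has entries
$\frac12\sum_{j\ne i}w_{ij}D_{ij}>0$. Put $z=W\one/\sqrt{\one^{\top}W\one}$. The
symmetric matrix $W-zz^{\top}$ annihilates $\one$, so its columns are relations
with sum zero. These relations form a line, because $z$ is not one of them. Hence
$W-zz^{\top}=\pm\mu\mu^{\top}$ for some $\mu$ on this line. By Lemma A1, the sign
is negative and $\mu\ne0$.
\end{proof}

\subsection{The First Mirror}

By \eqref{rel} we have $\sum_{j\ne i}\mu_jD_{ij}=0$ for each $i$. So $\mu_i$ cannot
be the only negative entry of $\mu$, nor the only positive one. Replacing $\mu$ by
$-\mu$ if necessary, and relabeling, we arrange that
\[
\mu_1,\mu_2,\mu_3\ge0,\qquad\mu_4,\mu_5<0.
\]

\begin{lemma}[A3]
$z_4=z_5$ and $\mu_4=\mu_5$.
\end{lemma}

\begin{proof}
Put $\lambda=\mu_5/\mu_4$. Interchanging $4$ and $5$ if necessary, assume that
$z_5/z_4\ge\lambda$. For $j\le3$ we have
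$w_{5j}=z_5z_j+|\mu_5|\mu_j\ge\lambda w_{4j}$, that is,
$D_{4j}\ge\lambda^{1/n}D_{5j}$. Applying \eqref{rel} to $\mu$ gives
\[
|\mu_5|D_{45}=\sum_{j\le3}\mu_jD_{4j}\ge\lambda^{1/n}\sum_{j\le3}\mu_jD_{5j}
=\lambda^{1/n}|\mu_4|D_{45}.
\]
Thus $\lambda\ge\lambda^{1/n}$, and $\lambda\ge1$ because $n>1$. Consequently
$z_5\ge z_4$, and $D_{4j}\ge D_{5j}$ for $j\le3$. Applying \eqref{rel} to $z$ gives
\[
(z_5-z_4)D_{45}=\sum_{j\le3}z_j(D_{5j}-D_{4j})\le0.
\]
So $z_5=z_4$, and then $\lambda=1$.
\end{proof}

It follows that $w_{4j}=w_{5j}$ for $j\le3$. So $x_1,x_2,x_3$ lie on the great
circle in the plane $(x_4-x_5)^{\perp}$, which is our first mirror. For
$\{i,j,k\}=\{1,2,3\}$ write
\[
a_i=D_{jk},\qquad b_i=D_{i4}=D_{i5},
\]
and choose the labels so that $a_1\ge a_2\ge a_3$.

Put $\kappa=|\mu_4|/z_4$. Since $w_{45}=z_4^2(1-\kappa^2)$ is positive, we have
$0<\kappa<1$. Define two more relations,
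\[
u=\frac{z+\kappa\mu}{\sqrt{1-\kappa^2}},\qquad
\ell=\frac{\kappa z+\mu}{\sqrt{1-\kappa^2}}.
\]
Then $W=uu^{\top}-\ell\ell^{\top}$, with $\ell_4=\ell_5=0$ and $u_4=u_5>0$. For
$\{i,j,k\}=\{1,2,3\}$ we obtain
\begin{equation}\label{ul}
a_i^{-n}=u_ju_k-\ell_j\ell_k,\qquad b_i^{-n}=u_4u_i,\qquad\ell_i\ge\kappa u_i>0.
\end{equation}
The relation $\ell$ shows that the origin is interior to the triangle $x_1x_2x_3$,
so this triangle is acute.

Subtracting two instances of \eqref{rel} for $u$ gives
\[
(u_j-u_i)a_k+2u_4(b_i-b_j)=u_k(a_i-a_j).
\]
By \eqref{ul}, the two terms on the left have the same sign. Therefore
\begin{equation}\label{sign}
\operatorname{sign}(b_i-b_j)=\operatorname{sign}(a_i-a_j).
\end{equation}

\subsection{Two Estimates}

We aim to show that the triangle is isosceles. This needs two rough bounds.

\begin{lemma}[A4]
$\kappa^2\ge(m-1)/(2m)$.
\end{lemma}

\begin{proof}
We have $\sum_{j\le3}\mu_j=2|\mu_4|$ and $\sum_{j\le3}\mu_jb_j=|\mu_4|D_{45}$. So
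some $j\le3$ has $b_j\le D_{45}/2$, that is, $w_{4j}\ge2^nw_{45}$. Lemma A1 says
that $|z_j-z_4|\le|\mu_j-\mu_4|$. Since $0\le\mu_j\le2\kappa z_4$, this gives
$z_j\le(1+3\kappa)z_4$. Hence
\[
2^n(1-\kappa^2)z_4^2\le w_{4j}=z_4z_j+|\mu_4|\mu_j\le(1+\kappa)(1+2\kappa)z_4^2,
\]
and so $\kappa\ge(2^n-1)/(2^n+2)$. For $m$ in $[1,2]$, $[2,3]$, $[3,\infty)$
respectively, $\kappa$ is at least $\frac12,\frac7{10},\frac56$, while
$(m-1)/(2m)$ is at most $\frac14,\frac13,\frac12$. For $m\le1$ there is nothing to
prove.
\end{proof}

\begin{lemma}[A5]
$a_3>4\sin^236^\circ>1.38$.
\end{lemma}

\begin{proof}
Let $\gamma_i$ be the angle of the triangle at $x_i$, so that
$a_i=4\sin^2\gamma_i$. Suppose that $\gamma_3\le36^\circ$. As the triangle is acute,
$\gamma_2>54^\circ$, and so $a_3<2<a_2$.

In the mirror plane, place $x_1,x_2,x_3$ at polar angles
$0,\,2\gamma_3,\,-2\gamma_2$. Write $\frac12(x_4+x_5)=-\rho(\cos\omega,\sin\omega)$
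with $0\le\rho<1$. Then
\[
b_1=2+2\rho\cos\omega,\qquad b_2=2+2\rho\cos(\omega-2\gamma_3).
\]
The first row of $W$ is a relation. Its component perpendicular to $x_1$,
multiplied by $2^n$, reads
\begin{equation}\label{force}
(2/a_3)^n\sin2\gamma_3-(2/a_2)^n\sin2\gamma_2
=\frac{2\rho\sin\omega}{(1+\rho\cos\omega)^n}.
\end{equation}
Replacing $n$ by $1$ decreases the left side, so the left side is at least
\[
\cot\gamma_3-\cot\gamma_2>\cot36^\circ-\cot54^\circ=2\tan18^\circ.
\]
In particular $\rho>0$, and we may take $0<\omega<180^\circ$. By \eqref{sign} we
have $b_1\ge b_2$, which now means $\omega\le\gamma_3$. So the right side of
\eqref{force} is at most
\[
\frac{2\sin\omega}{1+\cos\omega}=2\tan(\omega/2)\le2\tan18^\circ.
\]
This is a contradiction.
\end{proof}

\subsection{The Second Mirror}

\begin{lemma}[A6]
Two of the numbers $a_1,a_2,a_3$ are equal.
\end{lemma}

\begin{proof}
We construct a strictly concave function that takes the same value at
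$a_1,a_2,a_3$. Put $\Pi=a_1a_2a_3$ and
$S=a_1+a_2+a_3=9-\|x_1+x_2+x_3\|^2\le9$.

\medskip\noindent
{\bf Step 1: The function.} Given a relation $r$, let $c_i=r_ja_k+r_ka_j$ for
$\{i,j,k\}=\{1,2,3\}$. Then $a_ic_i=\Pi(r_j/a_j+r_k/a_k)$, so
\begin{equation}\label{indep}
\Pi\,\frac{r_i}{a_i}+a_ic_i=\frac12(a_1c_1+a_2c_2+a_3c_3)\qquad(i=1,2,3).
\end{equation}

First take $r=\ell$. By \eqref{rel}, the $c_i$ are equal and positive. So $\ell_i$
is a fixed positive multiple of $a_i(S-2a_i)$. Hence $S>2a_1$, and for some
constant $\Lambda>0$,
\[
\ell_j\ell_k\,a_i^n=\theta(a_i),\qquad\text{where}\quad
\theta(a)=\frac{\Lambda a^m}{S-2a}.
\]
By \eqref{ul} we have $u_ju_k\,a_i^n=1+\theta(a_i)$. Thus, up to positive factors
that do not depend on $i$,
\[
u_i\propto\frac{a_i^n}{1+\theta(a_i)},\qquad
b_i\propto u_i^{-1/n}\propto\frac{(1+\theta(a_i))^{1/n}}{a_i}.
\]

Now take $r=u$. By \eqref{rel}, $c_i=2(u_1+\dots+u_5)-2u_4b_i$. So \eqref{indep}
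says that, for certain constants $C_1,C_2,C_3>0$, the function
\[
G(a)=C_1\,\frac{a^m}{1+\theta(a)}-C_2\,(1+\theta(a))^{1/n}+C_3\,a
\]
takes the same value at $a_1,a_2,a_3$.

\medskip\noindent
{\bf Step 2: Concavity.} Let $\tau=2a/(S-2a)$. Both $\theta$ and $\tau$ increase
on $[a_3,a_1]$. At $a=a_3$ we have
$\theta/(1+\theta)=\ell_1\ell_2/(u_1u_2)\ge\kappa^2$. So Lemmas A4 and A5 give, on
the whole interval,
\[
(m+1)\theta\ge m-1,\qquad\tau>\frac{2.76}{9-2.76}>\sqrt2-1.
\]

Let $P=a^{-m}(1+\theta)=a^{-m}+\Lambda/(S-2a)$. Then
$aP'=a^{-m}(\theta\tau-m)$ and $a^2P''=a^{-m}(m(m+1)+2\theta\tau^2)$. Therefore
\[
a^{2m+2}\big(PP''-2(P')^2\big)
=m\big((m+1)\theta-(m-1)\big)+\theta\,(4m\tau+2\tau^2)>0.
\]
This says that $1/P=a^m/(1+\theta)$ is strictly concave.

Let $V=\theta^{1/n}$. Since $a(\log\theta)'=m+\tau$ and
$a^2(\log\theta)''=\tau^2-m$, we have
\[
n^2a^2\,V''/V=(m+\tau)^2+n(\tau^2-m)=m(\tau^2+2\tau-1)+2\tau^2>0.
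\]
So $V$ is convex. The expression $(1+\theta)^{1/n}=(1+V^n)^{1/n}$ is an increasing
convex function of $V$, so it too is convex in $a$.

Hence $G$ is strictly concave on $[a_3,a_1]$, and cannot take the same value at
three distinct points.
\end{proof}

\begin{proof}[Proof of the Symmetry Theorem]
Suppose that $a_i=a_j$, and let $k$ be the third index. By \eqref{sign}, $b_i=b_j$.
So $x_k,x_4,x_5$ lie in the plane $(x_i-x_j)^{\perp}$, while $x_k,x_i,x_j$ lie in
the plane $(x_4-x_5)^{\perp}$. The vectors $x_i-x_j$, $x_4-x_5$, $x_k$ are thus
mutually orthogonal. Taking their directions as coordinate axes puts the
configuration in the form $X(\alpha,\beta)$.
\end{proof}

\section{The Two Candidates Theorem}\label{sec:two}

{\bf Reading Guide:} This is Part B. It depends only on \S\ref{sec:prelim}. We
assume that $0<m\le7.6$, and write $\sigma=\alpha+\beta$ and $p=\alpha\beta$.

\subsection{Locating the Critical Points}

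\begin{lemma}[B1]
Let $(\alpha,\beta)\ne(0,\frac12)$ be a critical point of $f$ with
$\alpha\le\beta$. Then $\alpha>0$ and $\sigma<\frac12$.
\end{lemma}

\begin{proof}
By \eqref{grad}, $F_1(n)=F_2(n)=1$. This forces $\beta>0$, and if $\alpha=0$ it
forces $\beta=\frac12$.

Suppose that $\alpha<0$. From $F_1(n)=1$ we get
\[
2\beta>\Big(\frac{1-p}{1+\alpha}\Big)^n\ge1+n|\alpha|(1+\beta).
\]
So $\epsilon=2\beta-1$ lies in $(0,1)$. From $F_2(n)=1$ we then get
\[
(1+\epsilon)(1-\epsilon)^{-n}-1<2|\alpha|(1+\beta)^n
<\frac{2\epsilon}{n}\,(3/2)^m(1+\epsilon/3)^m.
\]
The left side vanishes at $\epsilon=0$, and its derivative is at least the convex
function $(n+1)(1-\epsilon)^{-n}$. By Jensen's inequality the left side is at least
\[
(n+1)\,\epsilon\,(1-\epsilon/2)^{-n}\ge(n+1)\,\epsilon\,(1+\epsilon/3)^m.
\]
Hence $n(n+1)<2(3/2)^{n-1}$. This fails at $n=1$ and at $n=9$. Since
$\log(n(n+1))$ is concave, it fails for all $n\in[1,9]$. So $\alpha>0$.

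Suppose that $\sigma\ge\frac12$. Then $2\beta\ge1-2\alpha$. Also
$(1+\beta)(1-\alpha)\ge1-p$. Hence
\[
F_1(1)-F_1(0)=\alpha\Big(\frac{2\beta(1+\beta)}{1-p}-\frac{1-2\alpha}{1-\alpha}\Big)\ge0.
\]
As $F_1$ is strictly convex, $F_1(n)>F_1(1)\ge F_1(0)=2\sigma\ge1$. This is a
contradiction.
\end{proof}

\subsection{Small Exponents}

\begin{lemma}[B2]
If $0<\alpha<\beta$ and $\sigma<\frac12$, then $F_1(y)>F_2(y)$ for $0<y\le4$.
\end{lemma}

\begin{proof}
The function $\Phi=F_1-F_2$ is a sum of four exponentials. Its bases are
\[
\frac1{2-2\alpha}<\frac1{2-2\beta}<\frac{1+\alpha}{1-p}<\frac{1+\beta}{1-p},
\]
and the corresponding coefficients have signs $+,-,+,-$. So $\Phi$ is positive
near $-\infty$ and negative near $+\infty$. We have $\Phi(0)=0$ and
\[
\frac{\Phi(-1)}{\beta-\alpha}=\frac{2(1-p)(1+\sigma)}{1+\sigma+p}-4(1-\sigma)<0.
\]
Next, expanding the fourth powers gives
\[
\frac{\Phi(4)}{2(\beta-\alpha)}=\frac{N_+}{(1-p)^4}-\frac{N_-}{16(1-\sigma+p)^4},
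\qquad N_\pm=1-6p\mp4p\sigma-p(\sigma^2-p).
\]
Here $p<\frac1{16}$, $N_+\ge1-9p$, $N_-\le1-4p$, and $2(1-\sigma+p)>1+2p$. Also
$(1+2p)^4/(1-p)^4\ge1+12p$. Therefore
\[
\frac{(1+2p)^4\,\Phi(4)}{2(\beta-\alpha)}\ge(1-9p)(1+12p)-(1-4p)=p(7-108p)>0.
\]
So $\Phi$ vanishes in $(-\infty,-1)$, at $0$, and in $(4,\infty)$. By
\S\ref{sec:exp} it has no other zero, and so it is positive on $(0,4]$.
\end{proof}

\begin{proof}[Proof of the Two Candidates Theorem for $m\le3$]
Suppose that $(\alpha,\beta)\ne(0,\frac12)$. Since $n\le4$, Lemmas B1 and B2 give
$\alpha=\beta=t\in(0,\frac14)$. At this point $F_1(n)$ has positive partial
derivatives with respect to $\alpha$ and $\beta$. So we can move away from $(t,t)$
along the curve $F_1(n)=1$, with $\beta$ increasing and $\alpha$ decreasing. Along
a short initial arc we have $f_\alpha=0$, and $f_\beta<0$ by Lemma B2. Thus $f$
decreases, which is a contradiction.
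\end{proof}

\subsection{Larger Exponents}

Now let $3\le m\le7.6$. We first bound the energy from below when $\beta\ge0.3$.
Write $\delta=\frac12-\beta$.

\begin{lemma}[B3]
For $0\le\alpha<1$ and $0.3\le\beta<\frac12$,
\[
2(1+\alpha)^{-m}+4(1-\alpha\beta)^{-m}\ge6-3.4\,\delta^2.
\]
\end{lemma}

\begin{proof}
Call the left side $L$. Since $\beta(1+\alpha)+(1-\alpha\beta)=1+\beta$, H\"older's
inequality gives $L^{1/n}(1+\beta)^{m/n}\ge(2\beta^m)^{1/n}+4^{1/n}$. Equivalently,
\[
L\ge4(1+\beta)\Big(\frac{1+\beta(2\beta)^{-1/n}}{1+\beta}\Big)^n.
\]
The last factor is a weighted power mean of order $1/n$, so it decreases as $n$
increases. As $n\le9$, we get
\[
L\ge H(\beta):=\frac{4(1+\beta q)^9}{(1+\beta)^8},\qquad q=(2\beta)^{-1/9}.
\]
We have $H(\frac12)=6$ and
\[
(\log H)'=8\,(q-1)\cdot\frac1{1+\beta}\cdot\frac1{1+\beta q}.
\]
On $(0,\frac12]$ each of the three variable factors is nonnegative, decreasing and
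convex. (For the last one, note that $\beta q$ is increasing and concave.) So
$(\log H)'$ is convex, and it vanishes at $\frac12$. It follows that
$\delta^{-2}\log(6/H)$ increases with $\delta$. At $\beta=0.3$, where
$\delta^{-2}=25$, we have
\[
\log(6/H(0.3))=0.02261\ldots
\]
Hence $H\ge6(1-\log(6/H))\ge6-150\times0.02262\,\delta^2\ge6-3.4\,\delta^2$.
\end{proof}

\begin{lemma}[B4]
For $0.3\le\beta<\frac12$ we have $\phi(\beta)-\phi(\frac12)>3.4\,\delta^2$. Also
\[
2(1.3)^{-m}+2^{-m}-\phi(\tfrac12)>0.136.
\]
\end{lemma}

\begin{proof}
Both claims say that $K(m)>0$, where
\[
K(y)=2(1+\beta)^{-y}-3(3/2)^{-y}+d^{-y}-3.4\,\delta^2.
\]
In the first claim $d=2-2\beta^2$. In the second, $d=2$ and $\beta=0.3$. In each
case $d>3/2>1+\beta$. So $K$ is positive near $-\infty$, negative at $0$, and
negative near $+\infty$. If $K(3)$ and $K(7.6)$ are positive, then $K$ has three
zeros outside $[3,7.6]$, and by \S\ref{sec:exp} it has none inside. So it suffices
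to treat $m=3$ and $m=7.6$.

For these values, the left side of the second claim equals $0.146\ldots$ and
$0.139\ldots$ respectively. For the first claim, note that $\phi'(\frac12)=0$.
Hence
\[
\psi(\beta):=\frac{\phi(\beta)-\phi(\frac12)}{\delta^2}
=\int_0^1(1-v)\,\phi''(\tfrac12-v\delta)\,dv.
\]
The fourth derivative of $\phi$ is positive, because this holds for $(1+t)^{-m}$
and because $(1-t^2)^{-m}$ is an even power series with positive coefficients.
Thus $\psi$ is convex. We have these values.
\begin{center}
\begin{tabular}{c|c|c|c}
$m$ & $\psi(0.3)$ & $\psi(0.35)$ & $\psi(0.4)$\\ \hline
$3$ & $4.68\ldots$ & $4.84\ldots$ & $5.08\ldots$\\
$7.6$ & $3.62\ldots$ & $3.58\ldots$ & $3.67\ldots$
\end{tabular}
\end{center}
By convexity, $\psi\ge2\psi(0.35)-\psi(0.4)$ on $[0.3,0.35]$, and
$\psi\ge\min\{\psi(0.35),\,2\psi(0.35)-\psi(0.3)\}$ on $[0.35,0.4]$. In both rows
$\psi(0.4)>\psi(0.35)$, so $\psi$ increases beyond $0.4$. All these lower bounds
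exceed $3.4$.
\end{proof}

For $\beta\le0.3$ we compare $f$ with the simpler function
\[
g(\alpha,\beta)=2(1+\alpha)^{-m}+2(1+\beta)^{-m}+C(1-p)^{-m},\qquad C=4+2^{1-m}.
\]
We have $(1-\alpha^2)(1-\beta^2)\le(1-p)^2$. So the arithmetic-geometric mean
inequality gives $f\ge g$, with equality when $\alpha=\beta$.

\begin{lemma}[B5]
At any local minimum of $g$ in $(0,1)^2$ we have $\alpha=\beta\ge1/m$.
\end{lemma}

\begin{proof}
The critical point equations are
\[
2(1+\alpha)^{-n}=C\beta(1-p)^{-n},\qquad2(1+\beta)^{-n}=C\alpha(1-p)^{-n}.
\]
Using them, we find that the Hessian of $g$ is $Cm(1-p)^{-n-1}$ times
\[
\begin{pmatrix}n\beta(1+\beta)/(1+\alpha)&1+mp\\[2pt]
1+mp&n\alpha(1+\alpha)/(1+\beta)\end{pmatrix}.
\]
This matrix has determinant $(1-p)(m^2p-1)$. So $p\ge1/m^2$.

The equations also show that $J:=\log\big(\beta(1+\beta)^{-n}\big)
-\log\big(\alpha(1+\alpha)^{-n}\big)$ vanishes. Hold $p$ fixed, and regard $J$ as
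an odd function of $v$, where $\alpha=\sqrt p\,e^{-v}$ and $\beta=\sqrt p\,e^{v}$.
Then
\[
\frac{dJ}{dv}=2-n\,\frac{\sigma+2p}{1+\sigma+p}.
\]
The fraction increases with $\sigma$ and with $p$, and it equals $2/n$ when
$\sigma=2/m$ and $p=1/m^2$. For $v\ne0$ we have $\sigma>2\sqrt p\ge2/m$, and so
$dJ/dv<0$. Hence $J$ vanishes only at $v=0$.
\end{proof}

\begin{proof}[Proof of the Two Candidates Theorem for $m>3$]
Suppose that $(\alpha,\beta)\ne(0,\frac12)$. We have $f(\alpha,\beta)\le T$, and
$0<\alpha\le\beta<\frac12$ by Lemma B1. If $\beta\ge0.3$, then Lemmas B3 and B4 give
\[
f(\alpha,\beta)\ge6-3.4\,\delta^2+2^{-m}+\phi(\beta)>T.
\]
So $(\alpha,\beta)$ lies in the square $Q=[0,0.3]^2$, and $\min_Qg\le T$.

On the top side of $Q$, the same two lemmas give
\[
g\ge6-0.136+2^{1-m}+2(1.3)^{-m}>T.
\]
On the left side of $Q$, we have $g_\alpha\le m(0.3\,C-2)<0$. The other two sides
are symmetric to these. So every minimum point of $g$ on $Q$ is interior. By
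Lemma B5 it has the form $(t,t)$ with $t\ge1/m$. For such a point,
\[
g(t,t)=f(t,t)\ge f(\alpha,\beta)\ge g(\alpha,\beta).
\]
Thus $(\alpha,\beta)$ is itself a minimum point of $g$ on $Q$. Hence
$\alpha=\beta\ge1/m$. Since $(\alpha,\beta)$ minimizes $f$, the common value is
$t_m$.
\end{proof}

\section{The Crossing Theorem}\label{sec:cross}

{\bf Reading Guide:} This is Part C. It depends on \S\ref{sec:prelim} and on
Lemma B1, which gives $t_m<\frac14$. We use the formula
\[
f(t,t)=4(1+t)^{-m}+4(1-t^2)^{-m}+2(2-2t^2)^{-m}.
\]

\subsection{The Derivative}

Suppose that $3<m\le7.6$ and $t=t_m\ge1/m$. By \eqref{tm},
\[
\frac2m\le2t<(1-t)^{m+1}\le\Big(1-\frac1m\Big)^{m+1}<\frac1e\Big(1-\frac1m\Big).
\]
So $m>1+2e>6.4$.

Because $t_m$ is a critical point, we can compute $\Delta'(m)$ with $t$ held fixed:
\begin{align*}
\Delta'(m)={}&-4\big[(1+t)^{-m}\log(1+t)+(1-t^2)^{-m}\log(1-t^2)\big]\\
&-\big[2(2-2t^2)^{-m}\log(2-2t^2)-2^{-m}\log2\big]+3(2/3)^m\log(3/2).
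\end{align*}
The second bracket is positive, since $\sqrt2<2-2t^2<2$. For the first bracket,
\eqref{tm} gives $(1+t)^{-m}>(1-t^2)^{-m}\cdot2t/(1-t)$. We also have
$\log(1+t)\ge t/(1+t)$ and $\log(1-t^2)\ge-t^2/(1-t^2)$. So the first bracket is at
least $t^2(1-t^2)^{-m-1}\ge1/m^2$. Therefore
\[
m^2\Delta'(m)<-4+1.22\,m^2(2/3)^m.
\]
The function $m^2(2/3)^m$ decreases for $m\ge5$, and equals $3.05\ldots$ at
$m=6.4$. Hence $\Delta'(m)<0$.

\subsection{The Two Endpoints}

Substituting \eqref{tm} into the formula for $f(t,t)$ gives
\[
f(t_m,t_m)=\frac{2(1+t_m)^{1-m}}{t_m}.
\]
First let $m=7.5$ and $t=0.13931$. Then
\[
(1-t)^{8.5}=0.279381\ldots<0.279389\ldots=2(1+2^{-8.5})\,t.
\]
So $t_m<t$, and
\[
f(t_m,t_m)>\frac{2(1+t)^{-6.5}}{t}=6.1500\ldots>6.1488\ldots=T.
\]
Thus $\Delta(7.5)>0$.

Now let $m=15_+/2=7.5244140625$ and $t=0.1391$. Then
\[
f(t_m,t_m)\le f(t,t)=6.147362\ldots<6.147382\ldots=T.
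\]
Thus $\Delta(15_+/2)<0$. This proves the Crossing Theorem, and with it the Phase
Transition Theorem. \qed

\section{References}

\begingroup
\setlength{\parindent}{0pt}
\setlength{\parskip}{6pt}

[{\bf CK}] H. Cohn and A. Kumar, \emph{Universally optimal distribution of points
on spheres}, J. Amer. Math. Soc. {\bf 20} (2007), 99--148.

[{\bf Co}] R. Connelly, \emph{Rigidity and energy}, Invent. Math. {\bf 66} (1982),
11--33.

[{\bf dL}] D. de Laat, \emph{Moment methods in energy minimization: new bounds for
Riesz minimal energy problems}, arXiv:1610.04905.

[{\bf DLT}] P. D. Dragnev, D. A. Legg and D. W. Townsend, \emph{Discrete
logarithmic energy on the sphere}, Pacific J. Math. {\bf 207} (2002), no. 2.

[{\bf DM}] P. D. Dragnev and O. R. Musin, \emph{Log-optimal $(d+2)$-configurations
in $d$-dimensions}, arXiv:1909.09909.

[{\bf KLT}] L. Kryvonos, L. Liehr and M. A. Taylor, \emph{Energy minimization for
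eight points on the sphere}, arXiv:2609.22077.

[{\bf MKS}] T. W. Melnyk, O. Knop and W. R. Smith, \emph{Extremal arrangements of
points and unit charges on a sphere: equilibrium configurations revisited}, Canad.
J. Chem. {\bf 55} (1977), 1745--1761.

[{\bf S1}] R. E. Schwartz, \emph{The five-electron case of Thomson's problem},
Experiment. Math. {\bf 22} (2013), 157--186.

[{\bf S2}] R. E. Schwartz, \emph{The phase transition in 5 point energy
minimization}, arXiv:1610.03303.

[{\bf S3}] R. E. Schwartz, \emph{Divide and conquer: a distributed approach to five
point energy minimization}, arXiv:2301.05090.

[{\bf Th}] J. J. Thomson, \emph{On the structure of the atom}, Philos. Mag. (6)
{\bf 7} (1904), 237--265.

[{\bf T}] A. Tumanov, \emph{Minimal biquadratic energy of 5 particles on
2-sphere}, Indiana Univ. Math. J. {\bf 62} (2013), 1717--1731.

\endgroup

\end{document}
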